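\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\norm}[1]{\|#1\|}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{algorithm}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title{Graeffe sequences, expansions in a complex base and the
  evaluation of integral $q$-series in AGM time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
The Arithmetic-Geometric Mean (AGM) gives $n$ bits of a period of an
elliptic curve, or of a value of a modular function, in time
$O(\M(n)\log n)$, where $\M(n)$ is the cost of an $n$-bit
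multiplication.  We prove that the same bound holds for evaluating any
power series with given integer coefficients of polynomial growth, at
any point of the open unit disc, complex or $p$-adic.  The series need
not satisfy a functional or differential equation of any kind.  As
applications, we obtain quasi-linear algorithms for Lambert series and
for false and mock theta functions, a bound for modular forms which is
quasi-linear in both the level and the precision, and quasi-linear
radix conversion to an arbitrary real or complex base.
\end{abstract}

\section{Introduction}\label{sec:intro}
Let
\[
   f(X)=\sum_{k\ge0}a_kX^k
\]
be a power series whose coefficients are integers, or Gaussian
integers, of at most polynomial growth.  We call $f$ an \emph{integral
$q$-series}.  The basic example is $\vartheta(X)=\sum_{k\in\Z}X^{k^2}$.
For a suitable basis $w_1,w_2$ of the period lattice of the elliptic
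curve $Y^2=4X(X+a^2)(X+b^2)$, the number $q=\exp(\pi iw_2/w_1)$
satisfies
\[
   b/a=\vartheta(-q)^2/\vartheta(q)^2,\qquad w_1=\pi\vartheta(q)^2/a,
\]
so that passing between a curve and its periods is a matter of
evaluating or inverting such series.  Here $q$ is usually
transcendental, and is known only through its digits.  We consider two
problems, for a complex number $q$ with $0<|q|<1$:
\begin{enumerate}
\item Given the coefficients of $f$, how quickly can $n$ bits of $f(q)$
  be found?
\item Given $z\in\C$, how quickly can we find a series with small
  integral coefficients whose value at $q$ agrees with $z$ to $n$ bits?
\end{enumerate}

When $f$ is modular, the AGM gives a very good answer to the first
question.  Write $\M(n)$ for the cost of multiplying $n$-bit integers.
Brent~\cite{brent} and Salamin~\cite{salamin} used the AGM to reach the
bound $O(\M(n)\log n)$ for~$\pi$, and Brent for the elementary
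functions; Dupont~\cite{dupont} obtained it for modular functions.
Cremona and Thongjunthug~\cite{CT} showed that the same quadratically
convergent iteration yields the periods and elliptic logarithms of
every elliptic curve over~$\C$.  Quasi-linear algorithms are now also
known for theta functions in any dimension~\cite{EK} and, by another
method, for solutions of linear differential equations~\cite{chud}.
Each of these algorithms depends on an equation satisfied by the
function.

Much less has been known for other series; see
\cite[\S2]{EHJ} for an account.  Horner's rule takes time
$O(n\M(n))$.  The methods of Paterson and Stockmeyer~\cite{PS} and of
Brent and Kung~\cite{BK} use about $\sqrt n$ multiplications at full
precision, so cannot go below $n^{3/2}$.  For $q$-hypergeometric sums
with quadratic exponents the number of such multiplications can be
brought down to $n^{1/4+o(1)}$ (see \cite{NS,BY}).  Binary splitting is
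quasi-linear, but needs $q$ to be an algebraic number of small degree
and height.

We will show that no equation is needed: \emph{every integral
$q$-series can be evaluated to $n$ bits, at every point of the open
unit disc, in time $O(\M(n)\log n)$}.  The algorithm is deterministic,
and uniform in $f$ and~$q$; the precise statements are
Theorems~\ref{thm:first} and~\ref{thm:second}, and
Theorem~\ref{thm:padic} is the $p$-adic version.  Since the first $n$
coefficients of $f$ may already occupy about $n\log n$ bits, this is
the cost of one multiplication of integers as long as the input.  The
second problem is solved, with bounded digits, in time
$O(\M(n)\log^2n)$ (Corollary~\ref{cor:radix}).  We know of no earlier
quasi-linear bound for either problem.  The proofs connect three kinds
of object:
\begin{itemize}
\item Graeffe sequences, which play the part of AGM sequences;
\item Relations, which are polynomials with small integral coefficients
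  almost vanishing at a given point $y$;
\item Expansions of complex numbers in powers of $y$.
\end{itemize}
Given a relation, its Graeffe sequence read forwards turns expansions
into numbers, and read backwards turns numbers into expansions.  The
two operations together double the accuracy of the relation.

The closest earlier result is the theorem of Kinoshita and
Li~\cite{KL}, that two formal power series can be composed in a
quasi-linear number of ring operations.  Ours is its analogue with a
number in place of the inner series.  It does not follow by writing $q$
as a series in $1/2$ and composing, since the composite then has of the
order of $n^2$ bits.  From \cite{KL} we take the observation that the
Graeffe iteration of Sch\"onhage~\cite{schonhage} and of Bostan and
Mori~\cite{BM} can halve the length of its data while doubling the size
of the coefficients, and also the idea of running the iteration in both
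directions.  For composition over finite fields there is an earlier
method of Kedlaya and Umans~\cite{KU}.  We do not use it, and an
adaptation of it to numbers would inherit its overhead of
$2^{O(\sqrt{\log n\log\log n})}$ (see \cite{HL}).  Our relations are
redundant versions of the expansions of~$1$ studied by
R\'enyi~\cite{renyi} and Parry~\cite{parry}.

Sections~\ref{sec:graeffe} and~\ref{sec:relations} treat Graeffe
sequences, relations and expansions, and Section~\ref{sec:construct}
shows how to find relations when $|y|$ is very small.  The main
theorems are deduced in Section~\ref{sec:main}, and carried over to the
$p$-adic numbers in Section~\ref{sec:padic}.  We finish with
applications and some small examples.

\medskip
\noindent\textbf{Conventions.}  Time means the number of steps of a
multitape Turing machine.  We assume that $\M(n)/(n\log n)$ is
increasing and that $\M(2n)=O(\M(n))$; by \cite{HH-mult} one may take
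$\M(n)=O(n\log n)$.  Put $R=\Z[i]$.  For a polynomial $h$, let
$\norm{h}$ be the sum and $\norm{h}_\infty$ the maximum of the absolute
values of its coefficients.  A complex input is supplied as a binary
approximation, with as many bits as a suitable constant times the
working precision.  We use the following known results.
\begin{enumerate}
\item[(A)] Division of $n$-bit numbers takes time $O(\M(n))$, and
  greatest common divisors and modular inverses take time
  $O(\M(n)\log n)$.  Two polynomials over $R$ with at most $m$ terms
  can be multiplied in time $O(\M(mB))$ if their coefficients, and
  those of the product, have $O(B)$ bits.  See \cite[Chapters
  1--3]{BZ}.
\item[(B)] (Harvey and van der Hoeven \cite{HH-matrix}.)  If
  $d=O(\log n)$, then two $d\times d$ matrices with $n$-bit integer
  entries can be multiplied in time $O(d^2\M(n))$.
\end{enumerate}

\section{Graeffe Sequences}\label{sec:graeffe}
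Gauss's identities for $a(X)=\vartheta(X)^2$ read
\[
   2a(X^2)=a(X)+a(-X),\qquad a(-X^2)^2=a(X)a(-X).
\]
Thus one step of the AGM takes a trace and a norm for the involution
$X\mapsto-X$, and replaces $X$ by $X^2$; in the language of \cite{CT},
it moves one place along a chain of lattices.  The special feature of
$\vartheta$ is that the same series reappears.  Rational functions have
a weaker property of this kind: the odd part of a rational function is
$X$ times a rational function of $X^2$.

Let $h,g\in R[X]$, with $g(0)\ne0$.  The \emph{Graeffe sequence}
starting at $(h_0,g_0)=(h,g)$ is defined by
\begin{equation}\label{eqn:graeffe}
\begin{split}
   2X\,h_{j+1}(X^2)&=h_j(X)g_j(-X)-h_j(-X)g_j(X),\\
   g_{j+1}(X^2)&=g_j(X)g_j(-X).
\end{split}
\end{equation}
For a power of two $m=2^J$, we put $m_j=m/2^j$ and
\[
   c_m(h)=g(0)^m\cdot\bigl(\text{the coefficient of $X^{m-1}$ in
   $h/g$}\bigr).
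\]
The first lemma is the algorithm of \cite{BM}, with its bit cost.

\begin{lemma}\label{lem:forward}
Let $B\ge1$ be an integer with $\norm{g},\norm{h}\le2^B$.  Then
$c_m(h)=h_J(0)\in R$.  This number, and all the polynomials $g_j\bmod
X^{m_j}$, can be computed in time $O(\M(mB)\log2m)$.
\end{lemma}

\begin{proof}
By \eqref{eqn:graeffe}, the odd part of $h_j/g_j$ is
$Xh_{j+1}(X^2)/g_{j+1}(X^2)$.  Hence the coefficient of $X^{m_j-1}$ in
$h_j/g_j$ is the same for all $j\le J$.  For $j=J$ it is
$h_J(0)/g_J(0)$, and $g_J(0)=g(0)^m$.

The pair $(h_j,g_j)$ modulo $X^{m_j}$ determines the next pair modulo
$X^{m_{j+1}}$, and by induction $\norm{h_j},\norm{g_j}\le2^{2^jB}$.  So
step $j$ multiplies polynomials with $m/2^j$ coefficients of $O(2^jB)$
bits, and takes time $O(\M(mB))$.
\end{proof}

The first $m$ coefficients of a multiple $\lambda/g$ may fill about
$m^2B$ bits, too many to write down.  Their fractional parts, however,
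can be found by traversing the sequence backwards, because the $g_j$
have integral coefficients.

\begin{lemma}\label{lem:backward}
Let $\norm{g}\le2^B$, and let $\lambda\in R[1/2]$ have $O(mB)$ bits.
In time $O(\M(mB)\log2m)$ one can compute $h\in R[X]$, of degree less
than $m$, such that
\begin{equation}\label{eqn:backward}
   h\equiv\lambda-gW\equiv gU\pmod{X^m}
\end{equation}
for some $U\in R[X]$ and some $W\in\C[X]$ with $\norm{W}_\infty\le1$.
If $g$ and $\lambda$ are real, then so are $h$ and $U$.
\end{lemma}

\begin{proof}
Put $P_j=2^j(B+1)+2$.  For $j=J,\dots,0$ we construct a polynomial
$W_j$ of degree less than $m_j$, whose coefficients have real and
imaginary parts in $2^{-P_j}\Z\cap[-\frac12,\frac12]$, such that
\begin{equation}\label{eqn:Wj}
   \lambda/g_j\equiv U_j+W_j+E_j\pmod{X^{m_j}},\qquad
   U_j\in R[X],\quad\norm{E_j}_\infty\le2^{1-P_j}.
\end{equation}
The polynomials $U_j$ and $E_j$ are not computed.

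The constant $W_J$ is found by dividing $\lambda$ by $g_J(0)$.  Given
$W_{j+1}$, form $g_j(-X)W_{j+1}(X^2)\bmod X^{m_j}$, round its
coefficients to $P_j$ binary places, and reduce them modulo $R$; call
the result $W_j$.  Since
\[
   \lambda/g_j(X)=g_j(-X)\cdot\lambda/g_{j+1}(X^2)
\]
and $g_j\in R[X]$, the congruence in \eqref{eqn:Wj} holds with
\[
   \norm{E_j}_\infty\le2^{2^jB}\,2^{1-P_{j+1}}+2^{-P_j}
   =2^{1-2^j-P_j}+2^{-P_j}\le2^{1-P_j}.
\]
As $m_jP_j=O(mB)$, each step takes time $O(\M(mB))$.

Now let $U=U_0$ and $W=W_0+E_0$.  We have
$\norm{E_0}_\infty\le2^{-B-2}$, so $\norm{W}_\infty\le1$.  The
polynomial $h=gU\bmod X^m$ lies in $R[X]$ and satisfies
\eqref{eqn:backward}.  Its coefficients differ from those of
$\lambda-gW_0\bmod X^m$ by at most $\norm{g}\norm{E_0}_\infty\le1/4$,
so we obtain them by rounding.
\end{proof}

\section{Relations and Expansions}\label{sec:relations}
Throughout this section $y$ is a complex number with
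\[
   |y|=\eta=2^{-b},\qquad b\ge16.
\]
For an integer $e\ge2$, a \emph{relation of order $e$} for $y$ is a
polynomial $g=1-aX+\cdots\in R[X]$ such that
\begin{equation}\label{eqn:relation}
   |a-1/y|\le1,\qquad\norm{g}\le\eta^{-5/4},\qquad|g(y)|\le\eta^e.
\end{equation}
We fix such a $g$.  Put $\rho=\eta^{1/2}$, and let $\Delta$ be the disc
$|X|\le\rho$.

\begin{lemma}\label{lem:root}
We have $|g|\ge1$ on the boundary of $\Delta$, and $|g'|\le2/\eta$ on
$\Delta$.  There is exactly one zero $\xi$ of $g$ in $\Delta$; it is
simple, and
\begin{equation}\label{eqn:root}
   |y-\xi|\le2\eta^{e+1},\qquad
   |g(y)-g'(\xi)(y-\xi)|\le\eta^{2e}/4.
\end{equation}
\end{lemma}

\begin{proof}
On the boundary, $|aX|\ge\eta^{-1/2}-1$, while
$|g(X)+aX|\le1+\rho^2\norm{g}\le1+\eta^{-1/4}$.  Since
$\eta^{-1/4}\ge16$, the first bound exceeds the second by more than~$1$.
So $|g|\ge1$ there, and by Rouch\'e's theorem $g$ has exactly one zero
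in $\Delta$, counted with multiplicity.

For $k\ge2$ we have $k\rho^{k-1}\le2\rho$ and $k(k-1)\rho^{k-2}\le2$.
Hence on $\Delta$
\[
   |g'+1/y|\le1+2\eta^{-3/4}\le1/(2\eta),\qquad|g''|\le2\eta^{-5/4}.
\]
The first inequality gives $|g'|\le2/\eta$ and, on integrating from
$\xi$ to $y$, also $|g(y)|\ge|y-\xi|/(2\eta)$.  This proves the first
part of \eqref{eqn:root}.  By Taylor's formula the left side of the
second part is at most $\eta^{-5/4}|y-\xi|^2\le4\eta^{2e+3/4}$, which
suffices.
\end{proof}

\subsection{From expansions to numbers}
The next statement is a form of Daniel Bernoulli's method for finding
the smallest root of a polynomial.

\begin{proposition}\label{prop:evaluate}
Let $t\ge1$, and let $m\ge4t$ be a power of two.  Then $c_m(1)\ne0$, and
for all $h\in R[X]$
\[
   \left|\frac{c_m(h)}{c_m(1)}-h(\xi)\right|\le3\norm{h}\eta^t.
\]
If $m\ge4e$, then $c_m(h)/c_m(1)$ is within $4\norm{h}\eta^e$ of $h(y)$.
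\end{proposition}

\begin{proof}
Put $\kappa=-1/(g'(\xi)\xi^m)$.  By the residue theorem,
\[
   c_m(h)-\kappa h(\xi)=\frac1{2\pi i}\int_{|X|=\rho}
   \frac{h(X)}{g(X)}\,\frac{dX}{X^m}.
\]
The right side has absolute value at most $\norm{h}\rho^{1-m}$, and
$|1/\kappa|\le(2/\eta)(2\eta)^m$.  Therefore
$|c_m(h)/\kappa-h(\xi)|\le\varepsilon\norm{h}$, where, since
$2\le\rho^{-1/8}$ and $m\ge4$,
\[
   \varepsilon=2^{m+1}\rho^{m-1}\le\rho^{(7m-9)/8}\le\rho^{m/2}\le\eta^t.
\]
In particular $|c_m(1)/\kappa-1|\le\varepsilon$, so $c_m(1)\ne0$.  As
$|h(\xi)|\le\norm{h}$, the quotient $c_m(h)/c_m(1)$ differs from
$h(\xi)$ by at most
$2\varepsilon\norm{h}/(1-\varepsilon)\le3\varepsilon\norm{h}$.  For the
last part take $t=e$, and use \eqref{eqn:root} together with the bound
$|h'|\le\norm{h}$ on $\Delta$.
\end{proof}

\subsection{From numbers to expansions}

\begin{proposition}\label{prop:expand}
Let $m\ge e+2$ be a power of two, and let $|\lambda|\le2$.  Then the
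polynomial $h$ of Lemma~\ref{lem:backward} satisfies
\[
   \norm{h}\le m\norm{g}+2,\qquad|h(y)-\lambda|\le3\eta^e.
\]
\end{proposition}

\begin{proof}
Every coefficient of $gW$ has absolute value at most $\norm{g}$.  This
gives the first bound, and shows that $h=\lambda-gW+X^mE$ with
$\norm{E}_\infty\le\norm{g}$.  Hence
\[
   |h(y)-\lambda|\le2|g(y)|+2\eta^m\norm{g}
   \le2\eta^e+2\eta^{e+3/4}\le3\eta^e.\qedhere
\]
\end{proof}

\section{Constructing Relations}\label{sec:construct}
To improve a relation $g$, we will expand the small number $g(y)$ in
powers of $y$ and subtract the expansion from $g$.  For this $g(y)$ is
needed to twice the accuracy which the last part of
Proposition~\ref{prop:evaluate} provides.  But that proposition gives
values at $\xi$ to any accuracy, and by \eqref{eqn:root} these are
enough.  Each improvement enlarges the coefficients, and it is to absorb
this growth that we require $y$ to be very small.

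From now on $N\ge2$ is the working precision, and
$\ell=\lceil\log_2N\rceil$.

\begin{proposition}\label{prop:construct}
Let $|y|=\eta=2^{-b}$, where
\begin{equation}\label{eqn:b-range}
   20\ell^2\le b\le N.
\end{equation}
Then a relation for $y$, of order $e$ with $N\le eb\le2N$, can be
computed in time $O(\M(N)\log N)$.
\end{proposition}

\begin{proof}
Put $e_j=2^j+1$, and let $J\ge0$ be least with $e_Jb\ge N$.  Then
$e_Jb\le2N$, whence $J\le\ell$ and $3e_J\le N\le\eta^{-1/4}$.  For
$j=0,\dots,J$ we construct a relation $g$ of order $e_j$ with
\begin{equation}\label{eqn:invariant}
   \deg g\le3e_j,\qquad\norm{g}\le2^{2+j(j+5)/2}/\eta.
\end{equation}
This bound for $\norm{g}$ implies the one in \eqref{eqn:relation},
because $2+\ell(\ell+5)/2\le5\ell^2\le b/4$.

For $j=0$, choose $a\in R$ within $1$ of $1/y$, and then $a_2\in R$
within $1$ of $(1-ay)/y^2$.  Both have absolute value at most
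$1+1/\eta$.  So $g=1-aX-a_2X^2$ satisfies $|g(y)|\le\eta^2$ and
$\norm{g}\le4/\eta$.

Suppose that $g$ has been found for some $j<J$.  Write $e=e_j$, and let
$\xi$ be as in Lemma~\ref{lem:root}.  We have
$\norm{g'}\le3e\norm{g}\le\eta^{-3/2}$.  Applying
Proposition~\ref{prop:evaluate} with $t=2e+2$ to the polynomials $X$ and
$g'$, and rounding the quotients, we find $x,d\in R[1/2]$ with
\[
   |x-\xi|\le4\eta^{2e+2},\qquad|d-g'(\xi)|\le4\eta^{2e+1/2}.
\]
Then $|d|\le3/\eta$, and
\[
   |d(y-x)-g'(\xi)(y-\xi)|\le12\eta^{2e+1}+8\eta^{3e+3/2}\le\eta^{2e}/4.
\]
By \eqref{eqn:root}, $d(y-x)$ is within $\eta^{2e}/2$ of $g(y)$.  So,
computing $d(y-x)/y^e$ from $O(eb)$ bits of $y$, we obtain
$\lambda\in R[1/2]$ with
\[
   |\lambda-g(y)/y^e|\le\eta^e;
\]
in particular $|\lambda|\le2$.  Let $h$ be the expansion of $\lambda$
given by Proposition~\ref{prop:expand} with $m=2^{j+2}\ge e+2$, and put
\[
   g^+=g-X^eh.
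\]
Since $e\ge2$, the first two coefficients are unchanged.  Moreover
\[
   |g^+(y)|\le4\eta^{2e}\le\eta^{2e-1}=\eta^{e_{j+1}},\qquad
   \norm{g^+}\le(m+1)\norm{g}+2\le2^{j+3}\norm{g},
\]
and $\deg(X^eh)\le5\cdot2^j\le3e_{j+1}$.  Thus $g^+$ is a relation of
order $e_{j+1}$ satisfying \eqref{eqn:invariant} for $j+1$.

By Lemmas~\ref{lem:forward} and~\ref{lem:backward}, with $B=O(b)$, this
step takes time $O(\M(e_jb)\log N)$.  The $e_j$ grow geometrically, so
the total is $O(\M(N)\log N)$.
\end{proof}

The following consequence is all that will be used later.

\begin{corollary}\label{cor:both}
Assume \eqref{eqn:b-range}.  There is an integer $m\le16N/b$, with
$\eta^m\le2^{-N}$, such that each of the following takes time
$O(\M(N)\log N)$:
\begin{enumerate}
\item given a non-zero $h\in R[X]$ with $\log\norm{h}=O(b)$, to compute
  $h(y)$ with error at most $5\norm{h}2^{-N}$;
\item given $\lambda\in\C$ with $|\lambda|\le1$, to compute $h\in R[X]$
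  of degree less than $m$ with $\norm{h}\le\eta^{-3/2}$ and
  $|h(y)-\lambda|\le4\cdot2^{-N}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $g$ and $e$ from Proposition~\ref{prop:construct}, and let $m$ be
the least power of two with $m\ge4e$.  Apply
Propositions~\ref{prop:evaluate} and~\ref{prop:expand}, allowing
$2^{-N}$ for rounding the quotient in (1) and for rounding $\lambda$
in~(2).  In (2) we have $m\norm{g}+2\le2N\eta^{-5/4}\le\eta^{-3/2}$.
\end{proof}

\section{Evaluation of Integral $q$-Series}\label{sec:main}
Corollary~\ref{cor:both} already solves our first problem when $|q|$ is
very small.  In general we apply it to a power $y=q^S$ with
$S=O(\ell^2)$, and split $f$ according to the exponents modulo~$S$.
Evaluating the $S$ pieces separately would give the bound
$O(\M(N)\log^3N)$.  To remove the two extra logarithms we combine the
pieces into a single polynomial in $y$ before evaluating.

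\subsection{Carrying}
Keep the notation of Corollary~\ref{cor:both}, and fix an integer $c$
with $2b\le c\le3b$.  Repeated multiplication of expansions makes their
coefficients grow.  We prevent this by a carrying step like that used in
the modular number systems of \cite{BIP}.

\begin{lemma}\label{lem:powers}
Let $|\lambda|\le\eta^3$ and $s\ge1$.  In time $O(\M(N)(s+\log N))$ one
can compute $u_0,\dots,u_{s-1}\in R[X]$, of degree less than $m$, with
\[
   \norm{u_j}_\infty\le2^{2c},\qquad
   |u_j(y)-\lambda^j|\le j\,2^{2c+2-N}.
\]
\end{lemma}

\begin{proof}
Since $|2^c\lambda|\le1$, Corollary~\ref{cor:both}(2) gives expansions
$r_0$ of $\lambda$ and $r_1$ of $2^c\lambda$, with
$\norm{r_0},\norm{r_1}\le2^{3b/2}\le2^{c-2}$.  Put $u_0=1$.  Given
$u_j$, round the coefficients of $2^{-c}u_j$ to obtain $Q\in R[X]$, and
write $u_j=P+2^cQ$.  Then $\norm{P}_\infty\le2^c$ and
$\norm{Q}_\infty\le2^{c+1}$.  The polynomial $v=Pr_0+Qr_1$ therefore has
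$\norm{v}_\infty\le2^{2c}$, and
\[
   |v(y)-\lambda u_j(y)|\le(|P(y)|+|Q(y)|)\cdot4\cdot2^{-N}
   \le24\cdot2^{c-N}.
\]
Let $u_{j+1}=v\bmod X^m$.  The truncation changes the value at $y$ by at
most $2^{2c+1}\eta^m\le2^{2c+1-N}$.  Hence
$|u_{j+1}(y)-\lambda u_j(y)|\le2^{2c+2-N}$, and the estimate follows by
induction since $|\lambda|\le1$.  Each step takes time
$O(\M(mb))=O(\M(N))$.
\end{proof}

\subsection{Change of base}

\begin{proposition}\label{prop:change}
Let $N$ be sufficiently large, $|q|\le1/2$ and $1\le s\le5\ell$.  Suppose
that $y=q^{s^2}$ has $|y|=2^{-b}$ with $20\ell^2\le b\le160\ell^2$.  Let
$f\in R[X]$ satisfy $\deg f<N$ and $\norm{f}_\infty\le N$.  Then in time
$O(\M(N)\log N)$ one can compute $H\in R[X]$ with
\[
   \norm{H}\le2^{O(\ell^2)},\qquad
   |H(y)-y^{6s}f(q)|\le2^{O(\ell^2)-N}.
\]
\end{proposition}

\begin{proof}
Discarding the terms of $f$ of degree $s^2m$ or more changes $f(q)$ by
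at most $2N\eta^m\le2N2^{-N}$.  Having done so, write
\[
   f(X)=\sum_{0\le j,k<s}X^{j+sk}f_{jk}(X^{s^2}),\qquad\deg f_{jk}<m.
\]
Let $u_j$ and $v_k$ be the polynomials given by Lemma~\ref{lem:powers}
for $\lambda=qy^3$ and for $\lambda=q^sy^3$ respectively, and put
\[
   U_j=X^{3(s-j)}u_j,\qquad V_k=X^{3(s-k)}v_k.
\]
These have degree $O(N/\ell^2)$.  Their values at $y$ are within
$\delta=s2^{2c+2-N}\le1$ of $y^{3s}q^j$ and $y^{3s}q^{sk}$.  Define
\begin{equation}\label{eqn:H}
   G_k=\sum_{j<s}U_jf_{jk},\qquad H=\sum_{k<s}V_kG_k.
\end{equation}
Since $|U_j(y)V_k(y)-y^{6s}q^{j+sk}|\le3\delta$ and $|f_{jk}(y)|\le2N$,
we have
\[
   |H(y)-y^{6s}f(q)|\le6Ns^2\delta,\qquad\norm{H}\le(m2^{2c})^2N^2,
\]
which are bounds of the stated form.

It remains to compute the $G_k$ in the time allowed.  The coefficients
of $U_j$ have $O(\ell^2)$ bits.  Cut them into pieces of $\ell$ bits, so
that
\[
   U_j=\sum_{t<T}2^{t\ell}U_{tj},\qquad T=O(\ell),\quad
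   \norm{U_{tj}}_\infty\le2^{\ell+1}.
\]
Then $G_k=\sum_t2^{t\ell}G_{tk}$, where $(G_{tk})$ is the product of the
$T\times s$ matrix $(U_{tj})$ and the $s\times s$ matrix $(f_{jk})$.  The
entries of all three matrices are polynomials with $O(N/\ell^2)$
coefficients of $O(\ell)$ bits.  Substitute $X=2^{C\ell}$, for a large
enough constant $C$, and separate real and imaginary parts.  The matrix
product is then read off from four products of integer matrices of size
$O(\ell)$, with entries of $O(N/\ell)$ bits.  As $\ell=O(\log(N/\ell))$,
result~(B) applies, and the time taken is
\[
   O(\ell^2\,\M(N/\ell))=O(\ell\,\M(N)).
\]
Cutting up $f$ (first modulo $s$, then each part modulo $s$ again),
cutting up the $U_j$, and assembling the $G_k$ need $O(\ell)$ passes over
$O(N\ell)$ bits; this is within the same bound, since $N\ell=O(\M(N))$.
Finally, $H$ needs $s$ further products, each taking time $O(\M(N))$.
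\end{proof}

\subsection{The evaluation algorithm}

\begin{theorem}[Evaluation of integral $q$-series, first
    version]\label{thm:first}
Let $n\ge2$, let $f\in\Z[i][X]$ have degree less than $n$ and
coefficients of absolute value at most $n$, and let $q\in\C$ with
$|q|\le1/2$.  Then $f(q)$ can be computed with error at most $2^{-n}$, by
a deterministic algorithm, in time $O(\M(n)\log n)$.  The implied
constant does not depend on $f$ or $q$.
\end{theorem}

\begin{proof}
We may suppose $n$ large.  Put $N=2n$.  Since $|f'|\le4n$ on the disc
$|X|\le1/2$, we may replace $q$ by a point of $R[1/2]$ in this disc,
having $O(N)$ bits, at the price of an error $O(n2^{-N})$.  If
$|q|\le2^{-N}$, then $f(0)$ is a good enough answer.  Otherwise let
$v\ge1$ be the integer with $2^{-v-1}<|q|\le2^{-v}$.

If $v\ge20\ell^2$, then $y=q$ satisfies \eqref{eqn:b-range}, and
Corollary~\ref{cor:both}(1) gives $f(q)$ with error at most
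$5n^22^{-N}$.

If not, let $s$ be the least positive integer with $s^2v\ge20\ell^2$.
Then $2\le s\le5\ell$, and $s^2v\le4(s-1)^2v<80\ell^2$.  For $y=q^{s^2}$
we have $s^2v\le b\le2s^2v$, so Proposition~\ref{prop:change} applies.
The few powers of $q$ which are needed as inputs are found to $O(N)$
bits by repeated squaring, in time $O(\M(N)\log\ell)$.  We compute $H$,
evaluate it at $y$ by Corollary~\ref{cor:both}(1), and divide by
$y^{6s}$.  The division multiplies the error by $2^{6sb}=2^{O(\ell^3)}$.
So the total error is $2^{O(\ell^3)-2n}$, which is less than $2^{-n}$ for
large~$n$.
\end{proof}

In the last case of the proof the steps are as follows.

\begin{algorithm}[Value of an integral $q$-series]\label{algo:main}
\hfill\break\vspace{-10pt}
\begin{itemize}
\item[\textbf{Input:}] $n$, $f$ and $q$ as in Theorem~\ref{thm:first}.
\item[\textbf{Output:}] $f(q)$, with error at most $2^{-n}$.
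\end{itemize}
\begin{enumerate}
\item Choose $N$ and $s$ as above, and set $y=q^{s^2}$.
\item Set $g=1-aX-a_2X^2$, as in Proposition~\ref{prop:construct}, and
  $e=2$.
\item While $|y|^e>2^{-N}$:
\begin{enumerate}
\item set $x=c_m(X)/c_m(1)$ and $d=c_m(g')/c_m(1)$, where $m$ is the
  least power of two with $m\ge8e+8$;
\item find an expansion $h$ of $d(y-x)/y^e$, with $4(e-1)$ terms, by
  Lemma~\ref{lem:backward};
\item set $g\leftarrow g-X^eh$ and $e\leftarrow2e-1$.
\end{enumerate}
\item Compute $H$ from \eqref{eqn:H}.
\item Output $y^{-6s}c_m(H)/c_m(1)$, where $m$ is the least power of two
  with $m\ge4e$.
\end{enumerate}
\end{algorithm}

We next allow larger coefficients, and points close to the unit circle.

\begin{theorem}[Evaluation of integral $q$-series, second
    version]\label{thm:second}
Fix $A\ge0$.  Let $f=\sum a_kX^k\in\Z[i][[X]]$ and $q\in\C$ satisfy
\[
   |a_k|\le2^\sigma(k+1)^A,\qquad|q|\le1-1/D,
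\]
for integers $\sigma\ge0$ and $D\ge2$, and let
$n\ge\max(2,\sigma,\log_2D)$.  Then $f(q)$ can be computed with error at
most $2^{-n}$, from the first $O(Dn)$ coefficients of $f$, in time
\[
   O\bigl(D\,\M(n)\,(\sigma+\log Dn)\bigr).
\]
The implied constants depend only on $A$.  In particular, for a fixed
integral $q$-series the time is $O(\M(n)\log n)$, uniformly on compact
subsets of the open unit disc.
\end{theorem}

\begin{proof}
Put $x=q^D$, so that $|x|\le1/2$, and write
$f(q)=\sum_{j<D}q^jf_j(x)$.  The $k$th coefficient of $f_j$ is at most
$2^\sigma D^A(k+1)^A$ in absolute value.  Let $n_1=Cn$, where the integer
$C$ is large in terms of $A$.  Cutting off all the $f_j$ after $n_1$
terms changes $f(q)$ by at most $2^{-n-2}$.

The remaining coefficients have at most $w=\sigma+O(\log Dn_1)$ bits.
Regard them as an array with $n_1$ rows and $D$ columns, stored row by
row.  The $f_j$ are its columns, and are obtained by interleaving rows in
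pairs, in $O(\log n)$ passes and time $O(Dnw\log n)$.

Writing the coefficients in base $2^r$, with
$r=\lfloor\log_2n_1\rfloor-1$, expresses each $f_j$ as
$\sum_t2^{rt}f_{jt}$, with $O(1+w/\log n)$ polynomials satisfying
$\norm{f_{jt}}_\infty\le n_1$.  We evaluate each of these at $x$ by
Theorem~\ref{thm:first}, with $n_1$ in place of $n$.  The resulting error
in $f(q)$ is $O(D2^{w-n_1})$, which is at most $2^{-n-2}$ when $C$ is
large.  These evaluations take time $O(D\M(n)(w+\log n))$.  Computing $x$
and summing over $j$ need only $O(D)$ further multiplications at
precision $O(n)$.
\end{proof}

\begin{remark}
Integrality is essential to the method.  It does not cover series such
as $\sum a_kX^k/k$, whose first $n$ coefficients may have a common
denominator with about $n$ bits.  Nor does it cover polynomials at points
of the unit circle.
\end{remark}

\section{The $p$-adic Case}\label{sec:padic}
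Let $p$ be a prime, and normalise $|\cdot|_p$ by $|p|_p=1/p$.  The norms
$\norm{h}$ and $\norm{h}_\infty$ keep their archimedean meaning, since
they measure the size of the data.

\begin{theorem}\label{thm:padic}
Let $n\ge2$, let $f\in\Z[X]$ have $\deg f<n$ and $\norm{f}_\infty\le n$,
and let $q\in p\Z_p$.  If $k\ge1$ and $p^k\le2^n$, then $f(q)\bmod p^k$
can be computed in time $O(\M(n)\log n)$, uniformly in $f$, $q$ and $p$.
\end{theorem}

\begin{proof}
We first prove the analogue of Corollary~\ref{cor:both}.  Let
$y\in p\Z_p$ have $|y|_p=\eta=2^{-b}$, subject to \eqref{eqn:b-range}, and
put $A=1/\eta$, a power of $p$.  A relation of order $e\ge2$ now means a
polynomial $g=A-aX+\cdots\in\Z[X]$ with
\[
   p\nmid a,\qquad\norm{g}\le\eta^{-5/4},\qquad|g(y)|_p\le\eta^e.
\]
By Hensel's lemma $g=(X-\xi)u$, where $\xi\in p\Z_p$, $u\in\Z_p[X]$ and
$u(0)$ is a unit.  It follows that $|\xi|_p=\eta$ and
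$|y-\xi|_p=|g(y)|_p\le\eta^e$.

For $h\in\Z[X]$, the polynomial $h-h(\xi)u/u(\xi)$ is divisible by
$X-\xi$ in $\Z_p[X]$, and $u$ is invertible in $\Z_p[[X]]$.  Hence
\[
   \frac hg-\frac{h(\xi)}{u(\xi)(X-\xi)}\in\Z_p[[X]].
\]
Taking the coefficient of $X^{m-1}$ gives
$c_m(h)\equiv\kappa h(\xi)\pmod{A^m}$, where $\kappa=-(A/\xi)^m/u(\xi)$
is a unit.  So Proposition~\ref{prop:evaluate} is replaced by
\begin{equation}\label{eqn:padic-eval}
   c_m(h)/c_m(1)\equiv h(\xi)\pmod{A^m},
\end{equation}
and we also have $h(\xi)\equiv h(y)\pmod{A^e}$.

To expand an integer $\lambda$ with $0\le\lambda<A^m$, where $m\ge e$,
apply Lemma~\ref{lem:backward}, and let $h$ be $\lambda$ \emph{minus} its
output.  Then $h\in\Z[X]$, and
\[
   h\equiv gW\equiv\lambda-gU\pmod{X^m},\qquad
   \norm{W}_\infty\le1,\quad U\in\Z[X].
\]
The first congruence gives $\norm{h}\le m\norm{g}$, and the second gives
$|h(y)-\lambda|_p\le\eta^e$.  This replaces
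Proposition~\ref{prop:expand}.

In the proof of Proposition~\ref{prop:construct}, start from the relation
$A-aX$ of order~$2$, where $0<a<A$ and $a\equiv A/y\pmod A$.  Given a
relation of order $e$, we have
$g(y)\equiv g'(\xi)(y-\xi)\pmod{A^{2e}}$.  So \eqref{eqn:padic-eval}
yields an integer $\lambda\equiv g(y)/y^e\pmod{A^e}$ with
$0\le\lambda<A^e$, and if $h$ is its expansion then $g^+=g-X^eh$ has
$|g^+(y)|_p\le\eta^{2e}$.  The bounds \eqref{eqn:invariant} hold as
before.  Each step now includes two modular inversions of $O(eb)$-bit
integers, which by (A) take time $O(\M(eb)\log N)$.  Hence
Corollary~\ref{cor:both} holds for $\Z[X]$ and all $\lambda\in\Z_p$, with
$p$-adic errors at most $2^{-N}$.

The constructions of Lemma~\ref{lem:powers} and
Proposition~\ref{prop:change} use only this corollary and exact
arithmetic on integer polynomials.  Their bounds on coefficients and time
are unchanged, and by the ultrametric inequality all errors stay at most
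$2^{-N}$.  Finally, take $N=2n$ and $q\in\Z$ with $0<q<p^k$, the case
$q\equiv0\pmod{p^k}$ being trivial.  We find
$1/|q|_p=\gcd(q,p^k)$, and follow the proof of Theorem~\ref{thm:first}
with $|q|_p$ in place of $|q|$.  The error is at most $2^{-n}\le p^{-k}$.
\end{proof}

As in Theorem~\ref{thm:second}, coefficients of polynomial growth are
handled by cutting them into a bounded number of pieces.

\section{Applications}\label{sec:applications}
\subsection{Non-modular series}
Consider the Lambert series, false theta series and mock theta function
\[
   \sum_{k\ge1}\frac{k^rq^k}{1-q^k},\qquad
   \sum_{k\ge0}(-1)^kq^{k(k+1)/2},\qquad
   F(q)=\sum_{k\ge0}\frac{q^{k^2}}{(1+q)^2\cdots(1+q^k)^2},
\]
where $r\ge0$ is a fixed integer; for odd $r$ the first is essentially an
Eisenstein series, so the interest lies in even $r$.

\begin{corollary}\label{cor:mock}
On any compact subset of the open unit disc, each of these functions can
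be evaluated to $n$ bits in time $O(\M(n)\log n)$, after a precomputation
which does not depend on $q$ and takes time $O(n\log^3n)$.
\end{corollary}

\begin{proof}
The first two are integral $q$-series.  The coefficients of $F$ grow too
fast, but Watson's identity \cite{watson}
\[
   F(q)\sum_{k\in\Z}(-1)^kq^{k(3k+1)/2}
   =1+4\sum_{k\ge1}\frac{(-1)^kq^{k(3k+1)/2}}{1+q^k}
\]
exhibits $F$ as a quotient of two integral $q$-series.  The denominator
equals $\prod_{k\ge1}(1-q^k)$, so has no zeros in the disc.  On expanding
the geometric series, each of our four integral $q$-series, taken to
$O(n)$ terms, becomes a sum of $O(n\log n)$ monomials described by
$O(\log n)$ bits each.  These are collected by a merge sort, and
Theorem~\ref{thm:second} applies.
\end{proof}

\subsection{Modular forms of large level}
For a modular function of level $L$, the approach of \cite{dupont}
requires an algebraic equation linking it to the theta constants, and
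this equation grows with $L$.  Our method needs only the Fourier
coefficients.

\begin{corollary}\label{cor:level}
Let $f$ be a normalised newform of fixed weight $k\ge2$ and level $L$,
with rational coefficients.  Let $\Im\tau\ge1/L$ and
$n\ge\log_24L$.  Given $q=\exp(2\pi i\tau)$ and the first $O(Ln)$
coefficients of $f$, one can compute the value of $f$ at $\tau$ with
error at most $2^{-n}$ in time $O(L\,\M(n)\log Ln)$.
\end{corollary}

\begin{proof}
The coefficients are integers with $|a_j|\le2j^{k/2}$, by Deligne's
bound, and $|q|\le1-1/(2L)$.  Apply Theorem~\ref{thm:second} with
$D=2L$.
\end{proof}

\subsection{Radix conversion}
The expansions of Corollary~\ref{cor:both} have rather large digits.  At
the cost of one more logarithm we can have digits of the natural size,
in any base.

\begin{corollary}\label{cor:radix}
Fix $r>0$, and let $r\le|q|\le1-r$ and $|z|\le1$.  For $n\ge2$ a power
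of two, one can compute in time $O(\M(n)\log^2n)$ digits
$d_1,\dots,d_n\in\Z[i]$ with
\[
   |d_k|\le1+1/|q|,\qquad\Bigl|z-\sum_{k=1}^nd_kq^k\Bigr|\le|q|^n.
\]
If $q$ and $z$ are real, then so are the digits.
\end{corollary}

\begin{proof}
Put $\theta_0=3/4$ and $\theta_j=\theta_{j-1}+1/(8j^2)$, so that
$\theta_j<1$ for all $j$.  For $m=2^j$ we find recursively
$h=\sum_{k=1}^md_kX^k$ with $|z-h(q)|\le\theta_j|q|^m$.  When $j=0$, take
$d_1$ within $3/4$ of $z/q$.  When $j\ge1$, first find $h_1$, with $m/2$
digits, for~$z$.  By Theorem~\ref{thm:second} we can compute, in time
$O(\M(m)\log m)$, a number $z_1$ within $|q|^{m/2}/(8j^2)$ of
$(z-h_1(q))/q^{m/2}$.  Then $|z_1|\le\theta_j<1$, so we may find $h_2$,
with $m/2$ digits, for $z_1$.  The polynomial $h=h_1+X^{m/2}h_2$ is as
required.  The time $T(m)$ satisfies $T(m)\le2T(m/2)+O(\M(m)\log m)$,
which gives the stated bound.
\end{proof}

\section{Examples}
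We have not implemented Algorithm~\ref{algo:main}, and its constants were
chosen to keep the proofs short.  The examples below are small enough to
check by hand, and only illustrate the basic operations.  In them $|y|$
is much larger than the estimates above require.

\begin{example}\label{ex:evaluate}
Let $y=e^{-\pi}=0.0432139182\ldots$, the value of $q$ for the square
lattice.  The polynomial
\[
   g=1-23X-3X^2-6X^3+2X^4-2X^5-4X^6-7X^7
\]
has $|g(y)|<y^7$.  Take $m=8$, and let
\[
   h=X+2X^2+2X^3+3X^4+2X^5+4X^6+2X^7
\]
be the beginning of the Lambert series $\sum X^k/(1-X^k)$.  The truncated
Graeffe sequence is
\begin{align*}
   h_1&=1+45X+79X^2+110X^3, & g_1&=1-535X-263X^2-148X^3,\\
   h_2&=580+30688X,         & g_2&=1-286751X,\\
   h_3&=166346268,          & g_3&=1.
\end{align*}
Starting instead from $(1,g)$ gives $c_8(1)=3530194464$.  Hence
\[
   c_8(h)/c_8(1)=0.04712099282\ldots,
\]
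while the sum of the Lambert series at $y$ is $0.04712099285\ldots$.
\end{example}

\begin{example}
With the same $y$, $g$ and $m$, take $\lambda=1/2$.  The fractional parts
of the coefficients of $\lambda/g$ are those of
$W=(1+X+X^3+X^4+X^6)/2$, and
\[
   \lambda-gW\equiv11X+13X^2+4X^3+13X^4+13X^5+7X^6+19X^7\pmod{X^8}.
\]
The value of this polynomial at $y$ is $0.49999999999\ldots$.
\end{example}

\begin{example}
Let $p=5$ and $y=10$.  The polynomial $g=5-3X-X^2+2X^3$ has
$g(y)=3\cdot5^4$.  For $h=X+2X^2+2X^3$ we find $c_4(h)=470$ and
$c_4(1)=7$.  As \eqref{eqn:padic-eval} predicts, $470/7$ and $h(10)=2210$
are both congruent to $335$ modulo $5^4$.
\end{example}

\begin{thebibliography}{99}

\bibitem{BIP} J.-C. Bajard, L. Imbert and T. Plantard, \emph{Modular
number systems: beyond the Mersenne family}, Selected Areas in
Cryptography 2004, Lecture Notes in Comput. Sci. 3357, Springer,
159--169.

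\bibitem{BM} A. Bostan and R. Mori, \emph{A simple and fast algorithm for
computing the $N$-th term of a linearly recurrent sequence}, Symposium on
Simplicity in Algorithms, SIAM, 2021, 118--132.

\bibitem{BY} A. Bostan and S. Yurkevich, \emph{Fast computation of the
$N$-th term of a $q$-holonomic sequence and applications}, J. Symbolic
Comput. \textbf{115} (2023), 96--123.

\bibitem{brent} R. P. Brent, \emph{Fast multiple-precision evaluation of
elementary functions}, J. ACM \textbf{23} (1976), 242--251.

\bibitem{BK} R. P. Brent and H. T. Kung, \emph{Fast algorithms for
manipulating formal power series}, J. ACM \textbf{25} (1978), 581--595.

\bibitem{BZ} R. P. Brent and P. Zimmermann, \emph{Modern Computer
Arithmetic}, Cambridge University Press, 2010.

\bibitem{chud} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Computer
algebra in the service of mathematical physics and number theory},
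Computers in Mathematics (Stanford, 1986), Dekker, 1990, 109--232.

\bibitem{CT} J. E. Cremona and T. Thongjunthug, \emph{The complex AGM,
periods of elliptic curves over $\C$ and complex elliptic logarithms},
J. Number Theory \textbf{133} (2013), 2813--2841.

\bibitem{dupont} R. Dupont, \emph{Fast evaluation of modular functions
using Newton iterations and the AGM}, Math. Comp. \textbf{80} (2011),
1823--1847.

\bibitem{EK} N. D. Elkies and J. Kieffer, \emph{Fast evaluation of
Riemann theta functions in any dimension}, preprint, 2025.

\bibitem{EHJ} A. Enge, W. Hart and F. Johansson, \emph{Short addition
sequences for theta functions}, J. Integer Seq. \textbf{21} (2018);
arXiv:1608.06810.

\bibitem{HH-matrix} D. Harvey and J. van der Hoeven, \emph{On the
complexity of integer matrix multiplication}, J. Symbolic Comput.
\textbf{89} (2018), 1--8.

\bibitem{HH-mult} D. Harvey and J. van der Hoeven, \emph{Integer
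multiplication in time $O(n\log n)$}, Ann. of Math. \textbf{193} (2021),
563--617.

\bibitem{HL} J. van der Hoeven and G. Lecerf, \emph{Fast multivariate
multi-point evaluation revisited}, J. Complexity \textbf{56} (2020),
101405.

\bibitem{KU} K. S. Kedlaya and C. Umans, \emph{Fast polynomial
factorization and modular composition}, SIAM J. Comput. \textbf{40}
(2011), 1767--1802.

\bibitem{KL} Y. Kinoshita and B. Li, \emph{Power series composition in
near-linear time}, Proc. 65th IEEE Symposium on Foundations of Computer
Science, 2024; arXiv:2404.05177.

\bibitem{NS} D. Nogneng and \'E. Schost, \emph{On the evaluation of some
sparse polynomials}, Math. Comp. \textbf{87} (2018), 893--904.

\bibitem{parry} W. Parry, \emph{On the $\beta$-expansions of real
numbers}, Acta Math. Acad. Sci. Hungar. \textbf{11} (1960), 401--416.

\bibitem{PS} M. S. Paterson and L. J. Stockmeyer, \emph{On the number of
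nonscalar multiplications necessary to evaluate polynomials}, SIAM J.
Comput. \textbf{2} (1973), 60--66.

\bibitem{renyi} A. R\'enyi, \emph{Representations for real numbers and
their ergodic properties}, Acta Math. Acad. Sci. Hungar. \textbf{8}
(1957), 477--493.

\bibitem{salamin} E. Salamin, \emph{Computation of $\pi$ using
arithmetic-geometric mean}, Math. Comp. \textbf{30} (1976), 565--570.

\bibitem{schonhage} A. Sch\"onhage, \emph{Variations on computing
reciprocals of power series}, Inform. Process. Lett. \textbf{74} (2000),
41--46.

\bibitem{watson} G. N. Watson, \emph{The final problem: an account of the
mock theta functions}, J. London Math. Soc. \textbf{11} (1936), 55--80.

\end{thebibliography}
\end{document}
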